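# Moderate deviations in sparse random graphs are local

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study deviations of order $b_n\sqrt n$, where $b_n\to\infty$ and $b_n/\sqrt n\to0$, in the sparse random graph $\mathcal G(n,c/n)$. We prove that two graph properties of probability at least $\exp(-Mb_n^2)$ are at edit distance $o(b_n\sqrt n)$ if their local statistics agree on this scale. Consequently, every parameter that changes boundedly under the addition of an edge is super-exponentially close to a function of finitely many local statistics. Examples are the independence number, the maximum cut and the bisection width. For the free energies of the hard-core model, the Potts antiferromagnet and the Viana–Bray spin glass, and for maximum cuts with continuous weights, we obtain the moderate deviation principle with a quadratic action functional. It holds on every such scale, for every $c>0$ and at every temperature. The proofs analyse the intensity of the edge arrival process under a change of measure.

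## 1 Introduction

The random graph $\mathcal G(n,p)$ has $n$ vertices, and each pair of them is joined independently with probability $p$. We take $p=c_n/n$ with $c_n\to c>0$. Building on Stepanov (1970) and O'Connell (1998), Puhalskii (2005) described the connected components of this graph on the scales of normal, moderate and large deviations. He encoded the components by a one-dimensional reflected process and applied limit theorems for semimartingales.

Many parameters of interest have no such encoding. Independence numbers, cuts and free energies depend on the whole graph, and for large $c$ they are governed by replica symmetry breaking. Bayati, Gamarnik and Tetali (2013) proved laws of large numbers for them. Variational formulas for the limits have recently been obtained for large classes of diluted models by OpenAI (2026) and Panchenko (2026). Normal deviations have been established under correlation decay by Cao (2021), for the matching number by Glasgow, Kwan, Sah and Sawhney (2024), and for the Ising ferromagnet by Coja-Oghlan et al. (2026). Chen, Dey and Panchenko (2017) treat mean-field spin glasses with an external field. The moderate deviation results that we know of concern components or explicit counts, as in Goldschmidt, Griffiths and Scott (2020).

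Our first result applies to all Lipschitz parameters at once. It says that a moderate deviation can only be produced by changing the frequencies of bounded neighbourhoods. A deviation that leaves these frequencies typical is super-exponentially unlikely. No convexity, correlation decay or law of large numbers is assumed. The result is deduced from an isoperimetric theorem for graph properties. It is similar in spirit to Friedgut's (1999) theorem that coarse thresholds have local causes, and to the mean-field approximations of Chatterjee and Dembo (2016) and Eldan (2018). The low-complexity hypothesis of the latter papers is replaced here by invariance under relabelling.

Our second result is the moderate deviation principle for several frustrated spin systems, without restrictions on the degree or the temperature. We find the asymptotics of the cumulant generating function for arguments tending to zero. They cover all scales from $\sqrt n$ to $o(n)$.

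We let the edges arrive one at a time and tilt the law of the final graph. The entropy of the tilted law is an integral of a function of the arrival intensity. This representation goes back to Föllmer (1985); see Budhiraja, Dupuis and Maroulas (2011) for the Poisson case. The intensity is a martingale, which bounds the total influence of the edges on it. Some sphere about a given pair of vertices therefore has small influence. Exchanging two isomorphic balls along such spheres shows that the intensity is nearly a function of the ball. This is the main new step.

The first result then follows from a coupling in the manner of Marton (1986). The second uses Herbst's argument, see Ledoux (2001), and the interpolation method of Guerra and Toninelli (2002) and Franz and Leone (2003). We use interpolation to obtain concavity, as Salez (2016) does for degree distributions. Deducing differentiability from convexity and a one-sided bound is familiar from Panchenko (2008).

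Section 2 states and discusses the results, and Section 3 contains preliminaries. Section 4 proves that the intensities are local. Section 5 treats general Lipschitz parameters. Sections 6 and 7 treat the spin systems.

## 2 The models and main results

Graphs are finite and loopless, and may have multiple edges. An edge may carry a mark $J$ from a compact interval $\mathcal J$. The marks of a random graph are independent with law $\rho$, which is a point mass in the unmarked case. For an edge $x=(u,v,J)$ we write $D_xf(G)=f(G+x)-f(G)$.

A *parameter* is an isomorphism-invariant real function of graphs. It is *$C$-Lipschitz* if $|D_xf|\le C$ and changing one mark by $h$ changes $f$ by at most $C|h|$. A *graph property* is an isomorphism-closed set of graphs on $[n]=\{1,\dots,n\}$. The distance $d(G,G')$ is the least number of edge additions and deletions that turn $G$ into $G'$.

The *ball* of radius $R$ about $v$ consists of the vertices within distance $R$ of $v$ and of the edges with an end at distance less than $R$. Vertices at distance less than $R$ are *interior*, and the others form the *sphere*. A *local function* $\xi(G,v)$ is a bounded measurable function of the isomorphism class of the rooted ball of some fixed radius. A *local statistic* is a Lipschitz parameter of the form $\sum_v\xi(G,v)$.

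Throughout, $c_n\to c>0$ and $\mathcal G=\mathcal G(n,c_n/n)$. We assume that
$$b_n\to\infty,\qquad b_n/\sqrt n\to0,\qquad a_n=b_n\sqrt n .$$
The first two statements concern unmarked graphs.

**Theorem 2.1.** *Let $\delta>0$ and $M>0$. There exist $\eta>0$ and local statistics $X_1,\dots,X_k$, depending only on $c,\delta,M$, such that the following holds for all large $n$. If graph properties $A$ and $B$ satisfy*
$$\mathbf P(\mathcal G\in A)\ge e^{-Mb_n^2},\qquad \mathbf P(\mathcal G\in B)\ge e^{-Mb_n^2},$$
*and $|X_i(G)-X_i(G')|\le\eta a_n$ for all $G\in A$, $G'\in B$ and $i\le k$, then $d(A,B)\le\delta a_n$.*

**Corollary 2.1.** *Let $\delta>0$ and $M>0$. There exist $\eta>0$ and a vector $X=(X_1,\dots,X_k)$ of local statistics, depending only on $c,\delta,M$, such that the following holds for all large $n$ and every 1-Lipschitz parameter $f$.*

1. *There is a function $\Phi_n:\mathbb R^k\to\mathbb R$ with*
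$$\mathbf P\bigl(|f(\mathcal G)-\Phi_n(X(\mathcal G))|>\delta a_n\bigr)\le e^{-Mb_n^2}.$$
2. *We have*
$$\mathbf P\bigl(|f(\mathcal G)-\mathbf Ef(\mathcal G)|>\delta a_n,\ \max_i|X_i(\mathcal G)-\mathbf EX_i(\mathcal G)|\le\eta a_n\bigr)\le e^{-Mb_n^2}.$$

We now introduce the spin systems. Consider the energy $\sum_{(u,v,J)\in G}J\,g(\sigma_u,\sigma_v)$ in two cases. In the *antiferromagnetic* case the spins take $q\ge2$ values, $g(\sigma,\sigma')=\mathbf 1(\sigma\ne\sigma')$ and $J\ge0$. In the *spin glass* case the spins are $\pm1$, $g(\sigma,\sigma')=\sigma\sigma'$ and $\rho$ is symmetric. The models are as follows.

- **(a)** $f(G)=\log\sum_Iz^{|I|}$, the sum being over the independent sets of $G$, where $z>0$.
- **(b)** $f(G)=\log\sum_\sigma\exp\bigl(\sum J\,g(\sigma_u,\sigma_v)\bigr)$ in either case, where $\rho\ne\delta_0$.
- **(c)** $f(G)=\max_\sigma\sum J\,g(\sigma_u,\sigma_v)$ in either case, where the support of $\rho$ is an interval containing $0$, on which $\rho$ has an almost everywhere positive density.

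Thus (a) is the hard-core model, and (b) comprises the Potts antiferromagnet and the Viana–Bray model. Model (c) includes the weighted maximum cut.

**Theorem 2.2.** *In each of the models (a), (b) and (c) there exists $\Sigma^2\in(0,\infty)$ such that, whenever $\lambda_n\to0$ and $n|\lambda_n|\to\infty$,*
$$\lim_{n\to\infty}\frac1{n\lambda_n^2}\log\mathbf E\exp\bigl(\lambda_n(f(\mathcal G)-\mathbf Ef(\mathcal G))\bigr)=\frac{\Sigma^2}2. \tag{2.1}$$

**Corollary 2.2.** *In these models let $\bar f_n=f(\mathcal G)-\mathbf Ef(\mathcal G)$. Then the following holds.*

1. *The sequence $\bar f_n/a_n$ obeys the large deviation principle for scale $b_n^2$ with action functional $x^2/(2\Sigma^2)$.*
2. *The $\bar f_n/\sqrt n$ converge, in distribution and with all moments, to a centred Gaussian variable with variance $\Sigma^2$.*
3. *For either choice of sign,*
$$\lim_{x\downarrow0}\limsup_{n\to\infty}\Bigl|\frac1{nx^2}\log\mathbf P(\pm\bar f_n\ge xn)+\frac1{2\Sigma^2}\Bigr|=0 .$$

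We comment on the results. Concentration of measure gives $d(A,B)=O(\sqrt M\,a_n)$ in Theorem 2.1. This order is attained when $A$ and $B$ prescribe different numbers of edges. The theorem says that local statistics are the only obstruction to a smaller distance.

The restriction $a_n=o(n)$ is necessary. For large $c$, the random bipartite graph with equal parts and edge probability $2c/n$ has the same local limit as $\mathcal G$, and its typical outcomes have probability $e^{-O(n)}$ under $\mathcal G$. Yet a comparison of maximum cuts shows that they are at distance of order $n$ from typical outcomes of $\mathcal G$.

The constant $\Sigma^2$ is given by (7.2). Theorem 2.2 extends to linear combinations of $f$ with the numbers of edges and of components, see Remark 7.1. For the number of components alone it gives, up to the centring, part 1 of Theorems 2.2 and 2.3 of Puhalskii (2005).

Theorem 2.2 does not cover the unweighted independence number or the unweighted maximum cut. Corollary 2.1 applies to them, but we do not identify their action functionals.

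## 3 Technical preliminaries

We work with the Poisson multigraph $G$ on $[n]$. Its edges form a Poisson process whose intensity $\mu_n$ is $c_n/n$ times the product of $\rho$ and the counting measure on unordered pairs. Each edge receives an independent *time*, uniform on $[0,1]$, and $G_s$ consists of the edges with times at most $s$. From now on, local functions may depend on the times.

It suffices to prove Theorems 2.1 and 2.2 for $G$, with arbitrary $c_n\to c$. Indeed, $G$ is simple with probability tending to $e^{-c^2/4}$, and given this event it is distributed as $\mathcal G(n,c_n/(n+c_n))$. This transfers Theorem 2.1, on increasing $M$ by 1. Next, keeping only the earliest edge on each pair gives $\mathcal G(n,1-e^{-c_n/n})$. The number $W$ of discarded edges has bounded exponential moments of all orders, so $\log\mathbf Ee^{t\lambda_nW}=O(|\lambda_n|)=o(n\lambda_n^2)$ for each $t$. Hölder's inequality with an exponent close to 1 then transfers (2.1).

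We use the Mecke equation and the Poincaré inequality $\operatorname{Var}Z\le\mathbf E\int(D_yZ)^2\,\mu(dy)$ for a Poisson process with intensity $\mu$; see Last and Penrose (2018). If $|D_xZ|\le C$, then Freedman's inequality for the edge exposure martingale gives, for both $G$ and $\mathcal G$,
$$\mathbf P(|Z-\mathbf EZ|>y)\le2\exp\Bigl(-\frac{y^2}{C'(n+y)}\Bigr), \tag{3.1}$$
where $C'$ depends only on $C$ and $\sup_nc_n$.

A local function of radius $R$ is *tame* if, for some $K$, it vanishes whenever the ball has more than $K$ edges. In that case, adding an edge changes $\sum_v\xi(G,v)$ by a bounded amount. Indeed, the term at $v$ can change only if $v$ is joined to an end of the new edge by a path of length less than $R$ whose vertices have degrees at most $K$.

A *small tilt* is a sequence of laws $\nu=\nu_n$ with densities proportional to $e^{\varphi_n(G)}$, where $\varphi_n$ is a $C|\lambda_n|$-Lipschitz parameter, $C$ is a constant and $0\ne\lambda_n\to0$. Under $\nu$ the vertices are exchangeable, and given the marked graph the times are still independent and uniform.

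**Lemma 3.1.** *Let $\nu$ be a small tilt.*

1. *For fixed $k$ and $Z\ge0$, with times included in the edges and in $\mu_n$,*
$$\mathbf E_\nu\sum Z(x_1,\dots,x_k;G-x_1-\dots-x_k)=(1+o(1))\int\mathbf E_\nu Z(x_1,\dots,x_k;G)\,d\mu_n^{\otimes k},$$
*the sum being over $k$-tuples of distinct edges of $G$.*
2. *Events of exponentially small $\mathbf P$-probability have $\nu$-probability tending to $0$.*
3. *The number of edges in a ball of fixed radius has bounded moments of all orders. For every local function $\xi$, the average $n^{-1}\sum_v\xi(G,v)$ converges in $L^2(\nu)$ to the mean of $\xi$ on the Poisson$(c)$ Galton–Watson tree with independent marks and times.*

*Proof.* Part 1 is the Mecke equation, since adding $k$ edges multiplies the density by $e^{O(\lambda_n)}$. Part 2 follows from the Cauchy–Schwarz inequality, as the density has second moment $e^{O(n|\lambda_n|)}$.

By part 1, each connected rooted multigraph has a bounded expected number of copies rooted at vertex 1. This gives the moment bounds. For tame $\xi$ the convergence follows from the usual local limit of $G$, from (3.1) and from part 2. The moment bounds extend it to all local functions. ∎

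Let $u_s(g)=\mathbf Ee^{\varphi_n(g+G')}$, where $G'$ is Poisson with intensity $(1-s)\mu_n$. The density of $G_s$ under $\nu$, relative to its law under $\mathbf P$, is $u_s(G_s)/u_0(\emptyset)$. By Girsanov's theorem, edges arrive under $\nu$ with intensity $r_s(x)\,\mu_n(dx)\,ds$, where
$$r_s(x)=\frac{u_s(G_s+x)}{u_s(G_s)}=\mathbf E_\nu\bigl[e^{D_x\varphi_n(G)}\,\big|\,G_s\bigr].$$
Our basic processes are
$$H_s(x)=\frac{r_s(x)-1}{\lambda_n}.$$
They are $\nu$-martingales, bounded by $2C$ for large $n$. Changing one mark of $G_s$ by $h$ changes $H_s(x)$ by $O(|h|)$. Let $D_yH_s(x)$ be the change of $H_s(x)$ when $y$ is added to $G_s$, and put
$$e_n(s,J)=\mathbf E_\nu H_s(1,2,J)^2,\qquad I_n(s,J)=\mathbf E_\nu\int\bigl(D_yH_s(1,2,J)\bigr)^2\mu_n(dy).$$

**Lemma 3.2.** *The function $e_n$ is non-decreasing in $s$, and for large $n$*
$$\int_0^tI_n(s,J)\,ds\le2e_n(t,J). \tag{3.2}$$
*The relative entropy of $\nu$ with respect to $\mathbf P$ is*
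$$\operatorname{Ent}(\nu)=(1+o(1))\,\frac{cn\lambda_n^2}4\int\!\!\int_0^1e_n(s,J)\,ds\,\rho(dJ). \tag{3.3}$$

*Proof.* The martingale $H_s(x)$ makes jumps $D_yH_s(x)$ at rate $r_s(y)\mu_n(dy)$, and $r_s\ge1/2$ for large $n$. This gives the first two claims.

The logarithm of the density is the sum of $\log r_{s-}(x)$ over the arrivals, minus $\iint(r_s-1)\,d\mu_n\,ds$. Its $\nu$-expectation is $\mathbf E_\nu\iint\pi(r_s)\,d\mu_n\,ds$, where $\pi(r)=r\log r-r+1$. Finally, $\pi(1+y)\sim y^2/2$ as $y\to0$, and $\mu_n$ has mass $c_n(n-1)/2$. ∎

## 4 Local approximation of the basic processes

Fix a small tilt, $s\in(0,1)$ and $J$. Write $H(u,v)=H_s(u,v,J)$ and $I_n=I_n(s,J)$. In this section all balls are taken in $G_s$.

Partition $\mathcal J$ into finitely many intervals of length at most $h$, with $h=0$ in the unmarked case. Call two marked rooted trees of depth at most $R$ equivalent if some isomorphism matches marks lying in the same interval. The equivalence classes are called *cells*. Let $p_T=p_T(s)$ be the probability that the ball of radius $R$ in the Poisson$(cs)$ Galton–Watson tree belongs to the cell $T$. Let $\mathcal T$ be the finite family of cells with at most $K$ edges and $p_T>0$.

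For $T,T'\in\mathcal T$, let $\mathbf 1_{TT'}(u,v)$ indicate that the balls about $u$ and $v$ belong to $T$ and $T'$, respectively. Let $Y_{TT'}$ be the mean of $H(u,v)$ over such ordered pairs $u\ne v$, or $0$ if there are none. Set
$$\hat H=\sum_{T,T'\in\mathcal T}Y_{TT'}\mathbf 1_{TT'} .$$

**Lemma 4.1.** *With $C_1$ depending only on the constant $C$ of the tilt,*
$$\sum_{T,T'\in\mathcal T}\mathbf E_\nu\bigl[(H(1,2)-Y_{TT'})^2\,\mathbf 1_{TT'}(1,2)\bigr]\le\frac{12I_n}R+C_1K^2h^2+o(1). \tag{4.1}$$

*Proof.* The left side is bounded, so we may assume that $I_n$ is bounded. For $1\le j\le R$, let $Q_j$ be the $\mu_n$-integral of $(D_yH(1,2))^2$ over the edges $y$ that have an end at distance exactly $j$ from $\{1,2\}$. An edge contributes to at most two of the $Q_j$. We can therefore choose $j$ with
$$\mathbf E_\nu Q_j\le2I_n/R .$$
A mean minimises the sum of squared deviations. Hence, by exchangeability, the left side of (4.1) does not decrease when the cells are replaced by their truncations to radius $j$. From now on balls and cells have radius $j$.

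Fix $T$ and $T'$. Let $\mathcal E$ be the event that $\mathbf 1_{TT'}(1,2)=\mathbf 1_{TT'}(3,4)=1$ and that the four balls are vertex-disjoint. Disjointness fails with probability $o(1)$. Let $\mathcal S$ be the set of possible edges that have an end in one of the four spheres and no end in any of the four interiors. Write $G_s=g+\Gamma$, where $\Gamma$ is the part of $G_s$ in $\mathcal S$. The balls, and hence $\mathcal E$ and $\mathcal S$, are determined by $g$.

Under $\mathbf P$, given $g$, the process $\Gamma$ is Poisson on $\mathcal S$ with intensity $s\mu_n$. On $\mathcal E$ its total mass is at most $4c_n(K+1)$. Let $\bar{\mathbf E}$ denote expectation with respect to this law. The conditional law of $\Gamma$ under $\nu$ has density proportional to $u_s(g+\Gamma)$, and
$$\bigl|\log\bigl(u_s(g+\Gamma)/u_s(g)\bigr)\bigr|\le C|\lambda_n|\,|\Gamma| .$$
The two conditional laws are thus at total variation distance $o(1)$, uniformly on $\mathcal E$.

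On $\mathcal E$ there is a permutation of $[n]$ that exchanges the balls about 1 and 3, exchanges the balls about 2 and 4, and fixes all other vertices. It preserves the Poisson law of $\Gamma$. It also preserves $g$, except that at most $4K$ marks change by at most $h$. Since $u_s$ is invariant under relabelling,
$$|\bar{\mathbf E}H(1,2)-\bar{\mathbf E}H(3,4)|=O(Kh).$$
Apply the Poincaré inequality under $\bar{\mathbf E}$ to $H(1,2)$ and to $H(3,4)$. All the quantities involved are bounded on $\mathcal E$, so we can return to $\nu$ with an error $o(1)$. By the symmetry between the two pairs,
$$\mathbf E_\nu\bigl[(H(1,2)-H(3,4))^2\mathbf 1_{\mathcal E}\bigr]\le6\,\mathbf E_\nu[(Q_j+Q')\mathbf 1_{\mathcal E}]+C_1K^2h^2\nu(\mathcal E)+o(1). \tag{4.2}$$
Here $Q'$ is the integral of $(D_yH(1,2))^2$ over the edges with an end in the ball about 3 or about 4.

To bound $Q'$, let $q_w$ be the same integral over the edges with end $w$. The $q_w$ are bounded, and $\mathbf E_\nu\sum_wq_w=2I_n$. Let $m_w$ be the number of vertices in the ball about $w$. Averaging over the labels 3 and 4, and using the Cauchy–Schwarz inequality and Lemma 3.1, we get
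$$\mathbf E_\nu Q'\le\frac2{n-2}\,\mathbf E_\nu\sum_wq_wm_w=O\bigl((I_n/n)^{1/2}\bigr)=o(1).$$

By Lemma 3.1, the proportion of pairs with $\mathbf 1_{TT'}=1$ tends to $p_Tp_{T'}$. Hence $\nu(\mathcal E)\to(p_Tp_{T'})^2$. Averaging over the labels 3 and 4 once more gives
$$\mathbf E_\nu[Q_j\mathbf 1_{\mathcal E}]\le p_Tp_{T'}\,\mathbf E_\nu[Q_j\mathbf 1_{TT'}(1,2)]+o(1).$$
Together with Jensen's inequality, it also gives
$$p_Tp_{T'}\,\mathbf E_\nu\bigl[(H(1,2)-Y_{TT'})^2\mathbf 1_{TT'}(1,2)\bigr]\le\mathbf E_\nu\bigl[(H(1,2)-H(3,4))^2\mathbf 1_{\mathcal E}\bigr]+o(1).$$
Substitute these bounds in (4.2), divide by $p_Tp_{T'}$, and sum over $T$ and $T'$. ∎

## 5 Moderate deviations for Lipschitz parameters

In this section we prove Theorem 2.1 and Corollary 2.1. There are no marks.

*Proof of Theorem 2.1.* Let $A=A_n$ and $B=B_n$ satisfy the hypotheses along a subsequence, for $\eta$ and $X_i$ to be specified. We show that $\limsup d(A,B)/a_n<\delta$.

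Put $\lambda_n=b_n/\sqrt n$, so that $a_n=n\lambda_n$. Let $\nu$ and $\nu'$ be the small tilts given by
$$\varphi_n=-C\lambda_n\,d(\cdot,A),\qquad\varphi_n'=-C\lambda_n\,d(\cdot,B).$$
The constant $C$ is chosen last. It is essential that the statistics $X_i$ will not depend on it.

Since $\mathbf Ee^{\varphi_n}\ge\mathbf P(A)$, we have
$$\operatorname{Ent}(\nu)+C\lambda_n\mathbf E_\nu d(G,A)=-\log\mathbf Ee^{\varphi_n}\le Mn\lambda_n^2 .$$
Both terms on the left are non-negative. By (3.3), for large $n$,
$$\mathbf E_\nu d(G,A)\le\frac{Ma_n}C,\qquad\int_0^1e_n(s)\,ds\le M_1:=\frac{4M}c+1. \tag{5.1}$$
The same bounds hold for $\nu'$ and $B$.

Construct $G\sim\nu$ and $G'\sim\nu'$ from one Poisson process of points $(s,x,z)$ with $z\in[0,2]$. A point adds $x$ to $G$ at time $s$ if $z\le r_{s-}(x)$, and adds it to $G'$ if $z\le r'_{s-}(x)$. For a random function $Z_s(u,v)$, let $\|Z_s\|$ be the expectation of the average of $|Z_s(u,v)|$ over ordered pairs. Let $\|Z\|=\int_0^1\|Z_s\|\,ds$. Then
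$$\mathbf Ed(G,G')\le(c/2+o(1))\,a_n\|H-H'\|. \tag{5.2}$$
Moreover, $\sup_sd(G_s,G_s')$ is at most the number of points with $|z-1|\le2C\lambda_n$. It is therefore $O(a_n)$ in $L^2$.

*Step 1: approximation by finitely many coefficients.* Put $\gamma=\delta/(28c)$. Choose $\vartheta\in(0,1/2)$ with $2\vartheta M_1\le\gamma^2$. By monotonicity, $e_n(1-\vartheta)\le M_2:=M_1/\vartheta$. Choose $R$ with $24M_2/R\le\gamma^2$. Then choose $K$ so that the Poisson$(c)$ ball of radius $R$ has more than $K$ edges with probability at most $\gamma^2/(2M_1)$.

By (5.1) and the Cauchy–Schwarz inequality, the times outside $[\vartheta,1-\vartheta]$ contribute at most $\gamma$ to $\|H\|$. The pairs not covered by cells of $\mathcal T$ contribute at most $\gamma+o(1)$. Lemma 4.1, (3.2) and bounded convergence now give
$$\limsup_n\int_\vartheta^{1-\vartheta}\|H_s-\hat H_s\|\,ds\le2\gamma. \tag{5.3}$$

Divide $[\vartheta,1-\vartheta]$ into $m$ equal intervals $\Delta$. The *block* $\beta=(\Delta,T,T')$ is the set of $(s,u,v)$ such that $s\in\Delta$ and $\mathbf 1_{TT'}(u,v)=1$ in $G_s$. Let $k$ be the number of blocks. Let $\bar H$ equal the mean $\bar H_\beta$ of $H$ on each block, and $0$ outside the blocks. We claim that, for some $m$ independent of $C$,
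$$\limsup_n\|H-\bar H\|\le7\gamma. \tag{5.4}$$

For $s,s'\in\Delta$, define $\hat H_{s',s}$ as $\hat H$ with the coefficients $Y_{TT'}$ taken at time $s'$ and the indicators taken at time $s$. Then
$$\|H_s-\hat H_{s',s}\|\le\|H_s-H_{s'}\|+\|H_{s'}-\hat H_{s'}\|+\|\hat H_{s'}-\hat H_{s',s}\| .$$
Average over $s'\in\Delta$, integrate over $s\in\Delta$, and sum over $\Delta$.

The first term contributes at most $(M_2/m)^{1/2}$, by the orthogonality of martingale increments. The second is bounded in (5.3). For the third, note that the $p_T(s)$ are bounded below on $[\vartheta,1-\vartheta]$ by some $p_*>0$. Hence $\limsup_n\mathbf E|Y_{TT'}|\le M_2^{1/2}/p_*$. The proportion of pairs whose indicator differs at times $s$ and $s'$ converges, by Lemma 3.1, to a number at most $2c(K+1)/m$. So the third term contributes $O(1/m)+o(1)$, with a constant independent of $C$.

For large $m$, it follows that on $[\vartheta,1-\vartheta]$ the function $H$ is within $3\gamma+o(1)$ of a function that is constant on the blocks and vanishes outside them. The map $H\mapsto\bar H$ is an $L^1$ contraction that fixes such functions. This proves (5.4), and the same argument applies to $H'$.

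*Step 2: the coefficients can be read from the final graph.* Let $N_T(g)$ be the number of vertices of $g$ whose ball is $T$. For $\beta=(\Delta,T,T')$, let $N_\beta$ count the ordered pairs $(u,v)$ such that an edge $uv$ arrives at a time $s\in\Delta$ and $\mathbf 1_{TT'}(u,v)=1$ in $G_{s-}$. Set
$$Z_\beta=N_\beta-c\int_\Delta\bigl(p_{T'}(s)N_T(G_s)+p_T(s)N_{T'}(G_s)\bigr)\,ds,\qquad w_\beta=\int_\Delta p_T(s)p_{T'}(s)\,ds .$$
The count $N_\beta$ differs by $O(\sqrt n)=o(a_n)$ in $L^2$ from its compensator
$$\frac{c_n}n\int_\Delta\sum_{u\ne v}\mathbf 1_{TT'}(u,v)\bigl(1+\lambda_nH_s(u,v)\bigr)\,ds .$$
The part involving $H$ equals $ca_nw_\beta\bar H_\beta+o(a_n)$ in $L^1$. The other part is $(c_n/n)\int_\Delta N_TN_{T'}\,ds+O(1)$.

In $L^2$ we have $N_T(G_s)-N_T(G_s')=O(a_n)$, and both counts equal $np_T(s)+o(n)$. We can therefore linearise the difference of the products $N_TN_{T'}$ for $G$ and $G'$. This gives, in $L^1$,
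$$ca_nw_\beta(\bar H_\beta-\bar H'_\beta)=Z_\beta-Z_\beta'+o(a_n). \tag{5.5}$$

Adding a timed edge $y$ changes $Z_\beta$ by at most a constant $C_2=C_2(c,R,K)$. For the integral this follows from tameness. In $N_\beta$, the contribution of another edge can change only if one of its ends is joined to an end of $y$ by a path of length less than $R$ of the following kind. Every edge of the path, and the edge in question, is among the $K+1$ earliest edges at each vertex of the path that it meets. There are boundedly many such edges.

Define $X_\beta(G)$ as the average of $Z_\beta$ over independent uniform times. It is a $C_2$-Lipschitz parameter. Each $u$ occurs first in at most one pair counted by $N_\beta$, because $T$ specifies the degree of $u$. Thus $X_\beta$ is a local statistic of radius $R+1$. These $k$ statistics are the $X_i$ of the theorem.

Under $\nu$ and $\nu'$, the times are independent and uniform given the graph. By the Efron–Stein inequality, $Z_\beta-X_\beta(G)$ and $Z'_\beta-X_\beta(G')$ are $O(\sqrt n)$ in $L^2$. The hypothesis on $A$ and $B$, together with (5.1), gives
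$$\mathbf E|X_\beta(G)-X_\beta(G')|\le(\eta+2C_2M/C)\,a_n. \tag{5.6}$$

*Step 3: conclusion.* The expected proportion of triples $(s,u,v)$ that are assigned differently to blocks by $G$ and $G'$ is $O(a_n/n)=o(1)$. Hence (5.5) and (5.6) imply
$$\|\bar H-\bar H'\|\le\sum_\beta w_\beta\,\mathbf E|\bar H_\beta-\bar H_\beta'|+o(1)\le\frac kc\Bigl(\eta+\frac{2C_2M}C\Bigr)+o(1).$$
Since $d(A,B)\le d(G,A)+d(G,G')+d(G',B)$, we obtain from (5.1), (5.2) and (5.4) that
$$\limsup_n\frac{d(A,B)}{a_n}\le7c\gamma+\frac{k\eta}2+\frac{(2+kC_2)M}C .$$
Take $\eta=\delta/(2k)$ and let $C\to\infty$. The right side tends to $\delta/2$. ∎

*Proof of Corollary 2.1.* Apply Theorem 2.1 with $\delta/2$ and $M+1$. Partition $\mathbb R^k$ into cubes of side $\eta a_n$. On a cube $Q$, let $\Phi_n$ equal a conditional median $m_Q$ of $f$ given $X\in Q$. The properties
$$\{X\in Q,\ f>m_Q+\delta a_n\}\quad\text{and}\quad\{X\in Q,\ f\le m_Q\}$$
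are at distance greater than $\delta a_n$, and the second is at least as probable as the first. So the first has probability less than $e^{-(M+1)b_n^2}$. The same holds for the lower deviation. By (3.1), a bounded number of cubes carry all but $e^{-(M+1)b_n^2}$ of the probability. Summing over them proves part 1.

For part 2, intersect the event $\{\max_i|X_i-\mathbf EX_i|\le\eta a_n/2\}$ with $\{|f-\mathbf Ef|>\delta a_n\}$ and with $\{|f-\mathbf Ef|\le\delta a_n/2\}$. The second intersection has probability tending to 1 by (3.1), and its distance from the first exceeds $\delta a_n/2$. Theorem 2.1 gives the claim with $\eta/2$ in place of $\eta$. ∎

## 6 Large deviations for Gibbs averages

Let $f$ be one of the models (a), (b), (c). In model (a), the spin $\sigma_v$ indicates that $v$ belongs to the independent set. We write $\langle\cdot\rangle_G$ for the Gibbs average, which in model (c) is the uniform average over the maximisers.

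For a function $V$ of the spins, let $f(G;V)$ be obtained by adding $V(\sigma)$ to the exponent in (a) and (b), or to the energy in (c). It is convex in $V$, and
$$f(G;V)-f(G)\ge\langle V\rangle_G. \tag{6.1}$$

An *observable* $\xi(G,\sigma,v)$ is a tame local function of radius $R\ge1$ that may also depend on the spins of the interior vertices. In model (c) it may depend on them only through the values of $g$ on the edges between interior vertices. We put $X=\sum_v\xi(G,\sigma,v)$.

**Lemma 6.1.** *For every observable there is a constant $m$ such that, for each $\delta>0$, the probability $\mathbf P(|\langle X\rangle_G/n-m|>\delta)$ is exponentially small in $n$.*

*Proof. Step 1: concavity.* For an arbitrary $V$, let $\Delta(u,v)$ be the $\rho$-average of the change of $f(G;V)$ caused by adding the edge $(u,v,J)$. Let $\langle\cdot\rangle$ include the term $V$. Up to an additive constant, $\Delta(u,v)$ equals
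$$\log(1-\langle\sigma_u\sigma_v\rangle),\qquad\int\log\bigl(1-(1-e^{-J})\langle\mathbf 1(\sigma_u=\sigma_v)\rangle\bigr)\,d\rho,\qquad\frac12\int\log\bigl(1-\tanh^2\!J\,\langle\sigma_u\sigma_v\rangle^2\bigr)\,d\rho$$
in model (a) and in the two cases of model (b), respectively. These formulas also define $\Delta(u,u)$. Expand the logarithms, and recall that entrywise powers of a positive semidefinite matrix are positive semidefinite. We get
$$\sum_{u,v}w_uw_v\Delta(u,v)\le0\quad\text{whenever}\quad\sum_uw_u=0. \tag{6.2}$$
The inequality passes to model (c) in the zero-temperature limit.

Fix $t\in(0,1]$, $\bar c>0$ and a finite list of rooted trees of depth at most $R$. A *piece* is either a single *active* vertex, or a tree from the list with independent marks and times and with a sign in $\{1,-1,0\}$. The vertices of depth $R$ in a tree piece are active. A tree piece contributes to $V$ its sign times $t\xi$, evaluated at its root.

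Let the vector $\mathbf k$ give the number of pieces of each shape and sign. Take their disjoint union, with $N$ active vertices in all, and add Poisson edges with intensity $\bar c/N$ on each pair of active vertices. Let $\Psi(\mathbf k)$ be the expectation of $f(\cdot\,;V)$ for this graph. Since $V$ does not involve active spins, each added edge has a bounded effect, in model (a) as well. Hence $\Psi$ is Lipschitz in $\mathbf k$.

Consider two such systems, with active sets $U_1,U_2$ of sizes $N_1,N_2$, and let $N=N_1+N_2$. Interpolate linearly between the edge intensities of their disjoint union and those of the merged system. By the Mecke equation, the derivative of the expectation is
$$-\frac{\bar cN_1N_2}{2N}\sum_{u\ne v}w_uw_v\,\mathbf E\Delta(u,v),\qquad w=\frac{\mathbf 1_{U_1}}{N_1}-\frac{\mathbf 1_{U_2}}{N_2}.$$
The omitted diagonal terms contribute $O(1)$. By (6.2),
$$\Psi(\mathbf k+\mathbf k')\ge\Psi(\mathbf k)+\Psi(\mathbf k')-O(1).$$
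Fekete's lemma shows that $\psi(\mathbf x)=\lim_n\Psi(\lfloor n\mathbf x\rfloor)/n$ exists. It is homogeneous and superadditive, hence concave.

*Step 2: cutting $G$ into pieces.* Make each vertex a *seed* independently with probability $\varepsilon\in(0,1)$. Let $X_S$ be the sum of $\xi$ over the seeds. Choose $K_\varepsilon$ so that the number $Z$ of edges in the Poisson$(c)$ ball of radius $R$ satisfies $\mathbf E[(1+Z)\mathbf 1(Z>K_\varepsilon)]\le\varepsilon$. Call a seed *good* if its ball is a tree with at most $K_\varepsilon$ edges and shares no vertex with the ball of another seed. The balls of the other seeds have expected total size $O(\varepsilon^2n)+o(n)$.

Given the seeds and their unmarked balls, the marks and times in the balls are independent. The remaining edges form a Poisson process on the vertices at distance at least $R$ from all seeds. Drop the terms of $X_S$ at the seeds that are not good, and delete the edges of their balls. Declare active every vertex that is not interior to a good ball, and add the missing Poisson edges between active vertices. The expected change of $f(G;\pm tX_S)$, and of $f(G)$, is $O(\varepsilon^2n)+o(n)$, uniformly in $t$.

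The result is a system of pieces with intensity $c_n/n$ on the active pairs. By local convergence, the numbers of pieces of each shape, divided by $n$, converge in $L^1$. The limiting density of tree pieces is at most $\varepsilon$. Let $\bar c$ be $c$ times the limiting density of active vertices. Let $\mathbf x^+,\mathbf x^-,\mathbf x^0$ be the limiting density vectors when all tree pieces have sign $1,-1,0$, respectively. Then
$$\frac{\mathbf Ef(G;\pm tX_S)}n=\psi(\mathbf x^\pm)+O(\varepsilon^2)+o(1),\qquad\frac{\mathbf Ef(G)}n=\psi(\mathbf x^0)+O(\varepsilon^2)+o(1). \tag{6.3}$$
Letting $\varepsilon\to0$ shows in particular that $\mathbf Ef(G)/n$ has a limit $F$.

*Step 3: random signs.* Starting with all signs equal to $0$, give the tree pieces independent uniform signs $\pm1$, one at a time. We claim that each step increases the expectation by at most $t\omega(t)$, where $\omega(t)\to0$ as $t\to0$ and $\omega$ does not depend on $\varepsilon$. In models (a) and (b), Jensen's inequality bounds the increase by $\log\cosh(t\|\xi\|_\infty)$.

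In model (c) we use the isolation argument of Mulmuley, Vazirani and Vazirani (1987). Only pieces with at most $K$ edges matter, where $K$ is the constant in the definition of tameness. For each feasible pattern $y$ of values of $g$ on the edges of the piece, the best total energy is $\sum_eJ_ey_e+A(y)$. Here $A(y)$ does not depend on the marks of the piece. Two patterns differ on some edge. Hence the best two patterns are within $2t\|\xi\|_\infty$ of each other with probability at most
$$4^K\sup_x\rho\bigl([x,x+4t\|\xi\|_\infty]\bigr),$$
which tends to $0$ with $t$. On this event the change is at most $t\|\xi\|_\infty$. On its complement the best pattern stays the same, and the changes for the two signs cancel. This proves the claim.

By concavity,
$$\psi(\mathbf x^+)+\psi(\mathbf x^-)\le2\psi\Bigl(\frac{\mathbf x^++\mathbf x^-}2\Bigr)\le2\psi(\mathbf x^0)+2\varepsilon t\omega(t). \tag{6.4}$$

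*Step 4: conclusion.* The function $\bar F(\tau)=\limsup_n\mathbf Ef(G;\tau X)/n$ is convex, and $\bar F(0)=F$. The average of $X_S$ over the seeds is $\varepsilon X$, so convexity in $V$ gives $\mathbf Ef(G;\pm\varepsilon tX)\le\mathbf Ef(G;\pm tX_S)$. Take $\varepsilon=t^2$ and $\tau=t^3$. By (6.3) and (6.4),
$$\bar F(\tau)+\bar F(-\tau)-2\bar F(0)=o(\tau).$$
Thus $\bar F$ is differentiable at $0$. Let $m=\bar F'(0)$.

By tameness, changing one edge or one spin changes $X$ by a bounded amount. So $D_xf(G;\tau X)$ is bounded, and (3.1) applies to $f(G;\tau X)$. Use (6.1) with $V=\pm\tau X$, where $\tau>0$ is so small that $\bar F(\pm\tau)\le F\pm\tau m+\tau\delta/2$. ∎

## 7 Normal and moderate deviations for free energies

Let $\nu$ be a small tilt. A uniformly bounded sequence $Y=Y_n$ of isomorphism-invariant functions of the timed graph is *stable* if $\mathbf E_\nu|D_xY|\to0$, where $x$ joins 1 and 2 and has an independent mark and time.

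A Lipschitz parameter $f$ is *regular* if, for every $J\in\operatorname{supp}\rho$ and all local functions $\xi,\xi'$, there is a constant $\ell=\ell_J(\xi,\xi')$ such that
$$\mathbf E_\nu\bigl[Y\,\xi(G,1)\,\xi'(G,2)\,D_{(1,2,J)}f(G)\bigr]-\ell\,\mathbf E_\nu Y\to0 \tag{7.1}$$
for every small tilt and every stable $Y$.

Let $\ell_{TT'}$ be this constant for the indicators that the balls in $G_s$ belong to the cells $T$ and $T'$. Define
$$\mathcal V(s,J)=\sup_{\mathcal T}\sum_{T,T'\in\mathcal T}\frac{\ell_{TT'}^2}{p_Tp_{T'}},\qquad\Sigma^2=\frac c2\int\!\!\int_0^1\mathcal V(s,J)\,ds\,\rho(dJ), \tag{7.2}$$
where the supremum is over the families of cells of Section 4.

**Lemma 7.1.** *Every regular parameter satisfies (2.1), with $\Sigma^2$ given by (7.2).*

*Proof.* Take $\varphi_n=\lambda_nf$, where $0\ne\lambda_n\to0$. Then
$$H_s(x)=\mathbf E_\nu[D_xf(G)\mid G_s]+O(\lambda_n).$$
Fix $s$, $J$ and $\mathcal T$, and put $Z_{TT'}=n^{-2}\sum_{u\ne v}H(u,v)\mathbf 1_{TT'}(u,v)$. By (7.1) with $Y=1$, we have $\mathbf E_\nu Z_{TT'}\to\ell_{TT'}$. Since $\hat H$ is an orthogonal projection of $H$ in the space of functions of pairs,
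$$e_n(s,J)=\sum_{T,T'}\frac{\mathbf E_\nu Z_{TT'}^2}{p_Tp_{T'}}+\mathbf E_\nu\bigl(H(1,2)-\hat H(1,2)\bigr)^2+o(1). \tag{7.3}$$
Hence $\liminf_ne_n\ge\mathcal V$.

Now consider a subsequence along which $I_n(s,J)\le K_0$. A random edge changes $H(u,v)$ by $O(n^{-1/2})$ in $L^2$, on average over $(u,v)$. By tameness, it changes a proportion $O(1/n)$ of the indicators. So $Z_{TT'}$ is stable. It is also a function of $G_s$. By (7.1),
$$\mathbf E_\nu Z_{TT'}^2=\mathbf E_\nu\bigl[Z_{TT'}\mathbf 1_{TT'}(1,2)D_{(1,2,J)}f(G)\bigr]+o(1)=\ell_{TT'}^2+o(1).$$
Lemma 4.1 and (7.3) give, along the subsequence,
$$\limsup_ne_n\le\mathcal V+\frac{12K_0}R+C_1K^2h^2+O\Bigl(1-\sum_{T\in\mathcal T}p_T\Bigr).$$
Let $h\to0$, then $K\to\infty$, then $R\to\infty$. We conclude that $(e_n-\mathcal V)\mathbf 1(I_n\le K_0)\to0$ pointwise.

By (3.2) and Fatou's lemma, $\liminf_nI_n<\infty$ almost everywhere. So $\mathcal V=\liminf_ne_n$ almost everywhere, and $\mathcal V$ is measurable. By (3.2) again, the set $\{I_n>K_0\}$ has measure $O(1/K_0)$. Hence $\iint e_n\to\iint\mathcal V$, and (3.3) yields
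$$\operatorname{Ent}(\nu)=(\Sigma^2/2+o(1))\,n\lambda_n^2 .$$

This holds for every sequence tending to zero, so it holds uniformly over the tilts $e^{\lambda f}$ with $0<|\lambda|\le|\lambda_n|$. Let $\Lambda(\lambda)=\log\mathbf Ee^{\lambda(f-\mathbf Ef)}$. The entropy of the tilt $e^{\lambda f}$ equals $\lambda^2(\Lambda(\lambda)/\lambda)'$, and $\Lambda(\lambda)/\lambda\to0$ as $\lambda\to0$. Integration from $0$ to $\lambda_n$ proves (2.1). ∎

It remains to prove regularity. Lemma 6.1 controls Gibbs averages, whereas (7.1) involves logarithms of such averages. We bridge the gap using small trees, copies of which occur in $G$ with positive density.

Let $\mathsf F$ be a tree whose vertices are 1, possibly 2, and $k$ new vertices. Give its edges independent marks and times, and let $G\oplus\mathsf F$ be the union of $G$ and $\mathsf F$. Let $\phi$ be a bounded measurable function of the marks and spins of $\mathsf F$. In model (c) we allow only the single edge $12$, with $\phi=w(J)g(\sigma_1,\sigma_2)$.

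**Lemma 7.2.** *For local functions $\xi,\xi'$ there is a constant $m$ such that, for every small tilt and every stable $Y$,*
$$\mathbf E_\nu\bigl[Y\,\xi(G,1)\,\xi'(G,2)\,\langle\phi\rangle_{G\oplus\mathsf F}\bigr]-m\,\mathbf E_\nu Y\to0,$$
*where the expectation includes the marks of $\mathsf F$.*

*Proof.* Suppose that $2\in\mathsf F$. Consider the embeddings $\iota$ of $\mathsf F$ into $G$ for which the images of the new vertices meet no further edges. Let $X$ be the sum over these embeddings of
$$\xi(G-\iota\mathsf F,\iota1)\,\xi'(G-\iota\mathsf F,\iota2)\,\phi ,$$
where $G-\iota\mathsf F$ is obtained by deleting the edges of the copy and $\phi$ is evaluated on the copy.

Group the terms by $\iota1$, and discard the groups for which a ball of suitable fixed radius about $\iota1$ is large. What remains is the sum of an observable. The discarded part is small in $L^1(\nu)$ after division by $n$, by the moment bounds of Lemma 3.1. Lemma 6.1 and part 2 of Lemma 3.1 therefore show that $\langle X\rangle_G/n$ converges in $L^1(\nu)$ to a constant $m'$ that does not depend on the tilt.

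Label the new vertices $3,\dots,k+2$, and let $\mathcal I$ be the event that these vertices are isolated in $G$. The tree has $k+1$ edges, so part 1 of Lemma 3.1 gives
$$m'\,\mathbf E_\nu Y=c^{k+1}\,\mathbf E_\nu\bigl[Y(G+\mathsf F)\,\xi(G,1)\,\xi'(G,2)\,\mathbf 1_{\mathcal I}\,\langle\phi\rangle_{G+\mathsf F}\bigr]+o(1). \tag{7.4}$$

We may replace $Y(G+\mathsf F)$ by $Y(G)$. To see this, add the edges of $\mathsf F$ one at a time, each attaching a further vertex to the current subtree $\mathsf F'$. By part 1 of Lemma 3.1, the expected absolute change at such a step is at most a constant times
$$\mathbf E_\nu\Bigl[n^{-2}\sum_{u\ne v}W_u\,|D_{(u,v)}Y(G)|\Bigr].$$
Here $W_u$ counts the copies of $\mathsf F'$ in $G$ with the attachment vertex at $u$, and the added edge has an independent mark and time. The $W_u$ have bounded second moments, so this tends to $0$ by stability.

On $\mathcal I$ we have $\langle\phi\rangle_{G+\mathsf F}=\langle\phi\rangle_{G\oplus\mathsf F}$. After this substitution, only $\mathbf 1_{\mathcal I}$ depends on the labels $3,\dots,k+2$. Averaging over these labels replaces it by $e^{-ck}$, so (7.4) proves the lemma.

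If $2\notin\mathsf F$, first average over the label 2, which replaces $\xi'(G,2)$ by its limiting mean. Then argue in the same way. ∎

*Proof of Theorem 2.2.* We verify (7.1) in each model.

*Model (b).* Let $\kappa(\sigma,\sigma')=q\mathbf 1(\sigma=\sigma')-1$, with $q=2$ for the spin glass. Then $e^{Jg}=C_J(1+\theta_J\kappa)$, where $\theta_J$ is continuous in $J$ and $0<|\theta_J|<1$ for $J\ne0$. With $\chi=\langle\kappa(\sigma_1,\sigma_2)\rangle_G\in[-1,q-1]$,
$$D_{(1,2,J)}f=\log C_J+\log(1+\theta_J\chi). \tag{7.5}$$

Let $\mathsf F$ be a path from 1 to 2 with marks $J_1,\dots,J_j$. Summing out its new spins gives a constant multiple of $1+\Theta\kappa(\sigma_1,\sigma_2)$, where $\Theta=\prod_i\theta_{J_i}$. For a bounded function $w$ of the marks, take $\phi=w/(1+\Theta\kappa(\sigma_1,\sigma_2))$. Then
$$\langle\phi\rangle_{G\oplus\mathsf F}=\frac w{1+\Theta\chi}.$$

Consider the signed measures $\mathsf M_n=\mathbf E_\nu[Y\xi(G,1)\xi'(G,2)\mathbf 1(\chi\in\cdot)]$ on $[-1,q-1]$. Pass to a subsequence along which $\mathsf M_n\to\mathsf M$ weakly and $\mathbf E_\nu Y\to y$. Let $\mathsf M^0$ be a fixed subsequential limit for $\nu=\mathbf P$ and $Y=1$. By Lemma 7.2 and the arbitrariness of $w$, the function
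$$\theta\mapsto\int\frac{(\mathsf M-y\mathsf M^0)(dx)}{1+\theta x}$$
vanishes at $\Theta$ for almost all choices of the marks. By continuity it vanishes at $\theta_J^j$ for all $j\ge1$, where $J\ne0$ is any point of $\operatorname{supp}\rho$. These points accumulate at $0$, where the function is analytic. All moments of $\mathsf M-y\mathsf M^0$ therefore vanish, so $\mathsf M=y\mathsf M^0$. By (7.5), this proves (7.1).

*Model (a).* Let $\chi(G)=\langle\sigma_1\rangle_G/(1-\langle\sigma_1\rangle_G)\in[0,z]$. Deleting vertex 1 decreases $f(G)$ by $\log(1+\chi(G))$. Hence
$$D_{(1,2)}f=\log\bigl(1+\chi(G+12)\bigr)-\log\bigl(1+\chi(G)\bigr).$$
Attaching $j$ leaves to vertex 1 multiplies $\chi$ by $(1+z)^{-j}$. Let $\mathsf F$ consist of these leaves, with or without the edge $12$, and let $\phi=1-\sigma_1$. Then
$$\langle\phi\rangle_{G\oplus\mathsf F}=\frac1{1+(1+z)^{-j}\chi},$$
where $\chi$ is $\chi(G+12)$ or $\chi(G)$, respectively. The argument just given applies to each of these two variables and proves (7.1).

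*Model (c).* The maximum is a convex and Lipschitz function of the mark of an added edge, so
$$D_{(1,2,J)}f=\int_0^J\langle g(\sigma_1,\sigma_2)\rangle_{G+(1,2,y)}\,dy .$$
Let $\rho'$ be the density of $\rho$. Apply Lemma 7.2 with $w(y)=\mathbf 1(\rho'(y)\ge\varepsilon)/\rho'(y)$ for $y$ between $0$ and $J$, and $w=0$ elsewhere. The omitted part of the integral tends to $0$ with $\varepsilon$, uniformly in $n$. This proves (7.1).

Lemma 7.1 now gives (2.1). To see that $\Sigma^2>0$, consider $\int D_{(1,2,J)}f\,\rho(dJ)$. It is non-positive in model (a). It is non-negative in the other models, by monotonicity in the antiferromagnetic case and by convexity and symmetry in the spin glass case. It equals a non-zero constant when 1 and 2 are isolated, an event whose probability tends to $e^{-2c}$. By the Cauchy–Schwarz inequality, $\iint e_n$ is bounded away from $0$. ∎

*Proof of Corollary 2.2.* For part 1, take $\lambda_n=tb_n/\sqrt n$ in (2.1) and apply the Gärtner–Ellis theorem; see Dembo and Zeitouni (1998). For part 2, take $\lambda_n=t/\sqrt n$, which gives convergence of the moment generating functions for all real $t$. If part 3 failed, it would fail along sequences $x_j\to0$ and $n_j\to\infty$ with $x_j\sqrt{n_j}\to\infty$. Taking $b_{n_j}=x_j\sqrt{n_j}$ would contradict part 1. ∎

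**Remark 7.1.** Regular parameters form a vector space, and the number of edges is regular. So is the number of components. Indeed, by the large deviation bounds of O'Connell (1998) and part 2 of Lemma 3.1, the largest component has its usual asymptotic density under any small tilt. The indicator that 1 and 2 are connected is therefore approximated in $L^1(\nu)$, as $K\to\infty$, by the product of the indicators that their components have more than $K$ vertices. These are local functions, and (7.1) follows from part 3 of Lemma 3.1. Thus (2.1) holds, with $\Sigma^2\ge0$, for linear combinations of $f$ and these two counts. This gives their joint normal and moderate deviation asymptotics.
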